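\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\WW}{\boldsymbol{\mathcal W}}
\newcommand{\Weyl}{\mathfrak W}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\tS}{\widetilde S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[On higher rank W-algebras associated to $(q,p)$ models]
{On higher rank W-algebras associated to $(q,p)$ models and their representations}
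\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simple Lie algebra $\g$ we study the vertex algebra $\WW_{q,p}(\g)$ defined by screening operators on a rescaled root lattice. We prove that it is $C_2$-cofinite if and only if $q=1$ or $\g=\mathfrak{sl}_2$. For $q=1$ this settles the $C_2$-cofiniteness conjecture for the Feigin--Tipunin algebras, in every type and for every $p\ge2$. We also show that these algebras are simple, and we classify their irreducible modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kernels of screening operators are a basic source of vertex algebras which are $C_2$-cofinite but not rational. In rank one they are well understood. The triplet algebra $\WW_{1,p}$ is $C_2$-cofinite by \cite{CF}, \cite{AM1}. For the extensions $\WW_{q,p}$ of Virasoro minimal models introduced in \cite{FGST}, the same property was proved by Adamovi\'c and Milas \cite{AM2} when $q=2$, and by Tsuchiya and Wood \cite{TW} in general (cf.\ also \cite{Nak}). The irreducible modules were classified in these papers and in \cite{AM3}. An extension of the theory to higher rank was suggested in \cite{AM2}, and it is the subject of the present paper.

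Let $\g$ be a simple Lie algebra of rank $\ell$, with root lattice $Q$ and lacing number $d\in\{1,2,3\}$. We give the short roots square length $2$. Throughout the paper
$$p\ge2,\qquad q\ge1,\qquad \gcd(q,dp)=1,\qquad L=\sqrt{pq}\,Q .$$
On the lattice vertex algebra $V_L$ we have the screening operators
$$S_i=e_0^{\sqrt{p/q}\,\alpha_i},\qquad \tS_i=e_0^{-\sqrt{q/p}\,\alpha_i^\vee}\qquad(1\le i\le\ell),$$
and we set
$$\WW_{1,p}(\g)=\bigcap_i\Ker_{V_L}\tS_i,\qquad
\WW_{q,p}(\g)=\bigcap_i\bigl(\Ker_{V_L}S_i\cap\Ker_{V_L}\tS_i\bigr)\quad(q\ge2).$$
Thus $\WW_{2,p}(\mathfrak{sl}_2)$ is the algebra of \cite{AM2}, while $\WW_{1,p}(\g)$ is the algebra of Feigin and Tipunin \cite{FT}, often denoted by $\mathcal W(p)_Q$.

For simply-laced $\g$, the $C_2$-cofiniteness of $\WW_{1,p}(\g)$ was conjectured in \cite[Conjecture 3.2(1)]{AM4}, following \cite{FT}. Sugimoto \cite{S1}, \cite{S2} proved that the simply connected group $G$ of $\g$ acts on this algebra. When $p$ is at least the Coxeter number minus one, he also showed that the algebra is simple, identified its $G$-invariants, and constructed some irreducible modules. Li and Sugimoto \cite{LS} extended these results to the remaining types. These works leave $C_2$-cofiniteness open. Our main result decides it for the whole family.

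\begin{theorem}\label{main}
The vertex algebra $\WW_{q,p}(\g)$ is $C_2$-cofinite if and only if $q=1$ or $\ell=1$.
\end{theorem}

For $\ell=1$ and $q\ge2$ we quote \cite{AM2}, \cite{TW}. All other cases are proved here. For $q=1$ we also determine the irreducible modules. Let $L^\circ$ be the dual lattice of $L$.

\begin{theorem}\label{class}
The vertex operator algebra $\WW_{1,p}(\g)$ is simple and irrational. It has exactly
$$|L^\circ/L|=p^\ell\det(\la\alpha_i,\alpha_j\ra)$$
inequivalent irreducible modules, namely the socles of the lattice modules $V_{L+\nu}$, $\nu\in L^\circ/L$.
\end{theorem}

The negative half of Theorem \ref{main} has a more precise form. Write $\PP(V)=V/C_2(V)$, where $C_2(V)$ is the span of all $u_{-2}v$.

\begin{theorem}\label{neg}
Let $q\ge2$, and let $\xi$ be an element of the Cartan subalgebra orthogonal to a long simple root. Then there is an algebra homomorphism $\PP(\WW_{q,p}(\g))\to\C$ which sends the conformal vector to $\frac12\la\xi,\xi\ra$.
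\end{theorem}

Here all roots count as long if $d=1$. In particular, $\WW_{2,p}(\g)$ is not $C_2$-cofinite for any $\g$ of rank at least two.

Let us describe the proof for $V=\WW_{1,p}(\g)$. As in \cite{AM1}, \cite{AM2}, the symmetry makes the non-invariant part of $\PP(V)$ nilpotent. In rank one, a single explicit relation then takes care of the conformal vector. In higher rank we replace such relations by a generating series. We take dual bases of a copy of $\g$ inside $V$ and form the invariant series $C(x)=\sum_tY(u^t,x)\tilde u^t$. Modulo $C_2(V)$ it is a Laurent polynomial. Computed with free fields at a point $\xi$, it involves the exponential $e^{\sqrt p\la\alpha,\xi\ra x}$ for every root $\alpha$, and this forces $\xi=0$. The same series, read in Zhu's algebra, shows that the highest weights of irreducible modules lie in $L^\circ$. The restriction on $p$ in \cite{S2} is removed by a product formula, which we derive from the Morris constant term identity in the appendix.

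Several questions remain. We do not compute $\dim\PP(\WW_{1,p}(\g))$ or construct projective covers, and we do not address the expected equivalence with modules for a small quantum group.

\section{Screening operators and Feigin--Fuchs modules}\label{screen}

We use \cite{LL} as a general reference. Identify the Cartan subalgebra $\h$ with its dual, and put
$$p_i=\tfrac p2\la\alpha_i,\alpha_i\ra,\quad a_i=\sqrt{p/q}\,\alpha_i,\quad b_i=-\sqrt{q/p}\,\alpha_i^\vee,\quad
\eta_0=\sqrt{p/q}\,\rho-\sqrt{q/p}\,\rho^\vee .$$
The Weyl group $\Weyl$, with simple reflections $\sigma_i$, has the shifted action $\sigma\cdot\eta=\sigma(\eta-\eta_0)+\eta_0$. Let $M(1)$ be the Heisenberg vertex algebra of $\h$, with conformal vector
$$\omega=\tfrac12\sum_t h_t(-1)^2\vac+\eta_0(-2)\vac\qquad(\{h_t\}\text{ an orthonormal basis of }\h).$$
The Fock module $F_\nu=M(1)\otimes e^\nu$ has lowest weight $\Delta_\nu=\frac12\la\nu,\nu\ra-\la\eta_0,\nu\ra$. The \emph{level} of a homogeneous $u\in F_\nu$ is $\wt u-\Delta_\nu$. For $u\in F_\mu$ we write $Y(u,x)$ for the usual intertwining operator from $F_\nu$ to $F_{\mu+\nu}$. The vertex operators of $V_L$ and of its modules differ from these by nonzero cocycle factors, which do not affect our arguments.

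If $\la\mu,b_l\ra\in\Z_{\ge0}$, then $Y(e^\mu,x)$ commutes with $\tS_l$ up to sign. This applies to $\mu=a_i$ for $i\ne l$. For $q=1$ we also have $S_i\tS_i=\tS_iS_i$ (cf.\ \cite{AM1}).

Fix $i$ for the rest of this section. For $r,s\in\Z$ let
$$\beta_{r,s}=\tfrac{1-r}2a_i+\tfrac{1-s}2b_i=\beta_{r+q,s+p_i},\qquad
h_{r,s}=\frac{(p_ir-qs)^2-(p_i-q)^2}{4p_iq}.$$
We say that $\nu$ has \emph{$i$-type} $(r,s)$ if its projection to $\C\alpha_i$ is $\beta_{r,s}$. Type $(r,1)$ means that $\la\nu,b_i\ra=r-1$. For $l\ne i$, adding $b_l$ increases $s$ by $\la a_i,b_l\ra$. If $\nu$ has $i$-type $(r,s)$, then
$$F_\nu=F_{r,s}\otimes F^\perp .$$
Here $F^\perp$ stands for a Fock module of $\alpha_i^\perp$. The factor $F_{r,s}$ is the Feigin--Fuchs module of lowest weight $h_{r,s}$ over a Virasoro algebra $Vir_i$ of central charge $c=1-6(p_i-q)^2/(p_iq)$. The operators $S_i$ and $\tS_i$ act on this factor and commute with $Vir_i$.

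We need the multiple screening operators of \cite{TK}, taken over the torus. For $j\ge1$ put $m=jq$ and $\delta=s-(k-j)p_i$. Define $S_i^{[jq]}:F_{kq,s}\to F_{(k-2j)q,s}$ to be the average over $|z_1|=\dots=|z_m|=1$ of
$$\prod_{t<t'}|z_t-z_{t'}|^{2p_i/q}\,(z_1\cdots z_m)^{\delta}\,e^{ma_i}
\exp\Bigl(\sum_{n>0,\,t}\frac{a_i(-n)}nz_t^n\Bigr)\exp\Bigl(-\sum_{n>0,\,t}\frac{a_i(n)}nz_t^{-n}\Bigr).$$
Put $S_i^{[0]}=1$. For $q=1$ we have $S_i^{[j]}=\pm S_i^j$.

\begin{lemma}\label{torus}
The operator $S_i^{[jq]}$ commutes with $Vir_i$, and it commutes up to sign with $\tS_l$ for $l\ne i$. For $j\ge1$ we have $S_i^{[jq]}e^{\beta_{kq,s}}\ne0$ if and only if $\delta\le0$.
\end{lemma}

\begin{proof}
Away from the diagonals, the integrand is locally a constant multiple of a branch of $z_1\cdots z_mY(e^{a_i},z_1)\cdots Y(e^{a_i},z_m)$. Its commutator with a Virasoro mode is therefore a total derivative. There are no boundary terms, since the integrand is continuous and vanishes on the diagonals.

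Let $n=\la a_i,b_l\ra$. Composing the integrand with $Y(e^{b_l},y)$ in the two orders gives the same normally ordered product, multiplied by $\prod_t(y-z_t)^n$ and by $\prod_t(z_t-y)^n$ respectively. This proves the second assertion.

The coefficients of the first exponential span all symmetric polynomials in the $z_t$. If $\delta\le0$, these include $(z_1\cdots z_m)^{-\delta}$, for which the average is positive. If $\delta>0$, every average vanishes by homogeneity.
\end{proof}

The following is part of the structure theory of Feigin and Fuchs \cite{FF} and Felder \cite{Fel}. See \cite[Propositions 4.8 and 4.10]{TW}, and \cite{AM1}, \cite{NT} for $q=1$.

\begin{proposition}\label{ff}
Let $k\in\Z$ and $1\le s\le p_i$. Then
$$\Soc F_{kq,s}\cong\bigoplus_{j\ge\max(0,1-k)}L^{Vir}(c,h_{(k+2j)q,s}),$$
and $F_{kq,s}/\Soc F_{kq,s}$ is semisimple. Moreover, $\Soc F_{kq,1}=\Ker_{F_{kq,1}}\tS_i$.
\end{proposition}

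In particular, every nonzero submodule meets the socle. For $k\ge1$ the module
$$\LL_{k,s}=U(Vir_i)\,e^{\beta_{kq,s}}\subset F_{kq,s}$$
is the summand with $j=0$, so it is irreducible. The summands are pairwise inequivalent, and so Lemma \ref{torus} gives an isomorphism
\begin{equation}\label{socle}
\sum_jS_i^{[jq]}:\ \bigoplus_{j\ge\max(0,1-k)}\LL_{k+2j,s}\ \xrightarrow{\ \sim\ }\ \Soc F_{kq,s}\qquad(k\in\Z,\ 1\le s\le p_i).
\end{equation}

\begin{lemma}\label{lef}
Let $q=1$ and $n\ge0$.
\begin{itemize}
\item[(i)] $S_i^n$ is injective on $F_{n+1,s}$ for $1\le s\le p_i$.
\item[(ii)] $S_i^n$ maps $\Ker_{F_{n+1,1}}\tS_i$ onto $\Ker_{F_{1-n,1}}\tS_i$.
\item[(iii)] $\Ker_{F_{n+1,1}}S_i^{n+1}=\LL_{n+1,1}\subset\Ker\tS_i$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{socle}, $S_i^n$ maps $\Soc F_{n+1,s}$ isomorphically onto $\Soc F_{1-n,s}$. This gives (i) and (ii). If $S_i^{n+1}u=0$, then $S_i^{n+1}$ kills $\tS_iu\in F_{n+1,-1}=F_{n+2,p_i-1}$. So $\tS_iu=0$ by (i), and $u$ lies in the socle. There $S_i^{n+1}$ kills the summand with $j=0$ by Lemma \ref{torus}, and it is injective on the sum of the others by \eqref{socle}.
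\end{proof}

\begin{lemma}\label{fusion}
For $k\ge1$, the coefficients of $Y(e^{\beta_{1,2}},x)$ map $\LL_{k,1}$ into $\LL_{k,2}$.
\end{lemma}

\begin{proof}
Since $e^{\beta_{1,2}}$ is primary, it is enough to show that $Y(e^{\beta_{1,2}},x)e^{\beta_{kq,1}}$ vanishes in $F_{kq,2}/\LL_{k,2}$. Otherwise its first nonzero coefficient is a vector of lowest weight in the submodule generated by all the coefficients. The relation $(L(-1)^2-\frac q{p_i}L(-2))e^{\beta_{1,2}}=0$ gives the usual second order differential equation, by which this weight is $h_{kq,2}$ or $h_{kq,0}$. But all weights of the quotient lie in $h_{kq,2}+\Z_{>0}$, and $h_{kq,0}-h_{kq,2}=kq-q/p_i\notin\Z$.
\end{proof}

\section{The principal $\mathcal W$-algebra inside $M(1)$}\label{princ}

We regard every Fock module as the polynomial ring in the variables $x_{t,n}=h_t(-n)$, $n\ge1$. The \emph{degree} of a vector is its degree as a polynomial, and its \emph{symbol} is its part of top degree. For $\xi,\eta\in\h$ define ring homomorphisms $\phi_\xi,\chi_\eta:F_\nu\to\C$ by
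$$\phi_\xi(h(-n))=\delta_{n,1}\la h,\xi\ra,\qquad \chi_\eta(h(-n))=(-1)^{n-1}\la h,\eta\ra .$$
On $M(1)$, the $\phi_\xi$ are the characters of $\PP(M(1))=\C[\h]$. For homogeneous $u\in F_\mu$, the component of $Y(u,x)e^\eta$ of level zero is $\chi_\eta(u)e^{\mu+\eta}$ times a power of $x$. In particular, $o(u)e^\eta=\chi_\eta(u)e^\eta$ for $u\in M(1)$, where $o(u)=u_{\wt u-1}$ is extended linearly.

\begin{lemma}\label{wick}
Let $u\in F_\mu$ and $v\in F_{-\mu}$ have weight $N$, and let $u_{2N-1}v=\vac$. Then
$$x^{2N}\phi_\xi(Y(u,x)v)=e^{\la\mu,\xi\ra x}f(x),\qquad x^{2N}\chi_\eta(Y(u,x)v)=(1+x)^{\la\mu,\eta\ra}g(x),$$
where $f$ is a polynomial, $g$ is a rational function, and $f(0)=g(0)=1$.
\end{lemma}

\begin{proof}
Apply the annihilation operators and zero modes in $Y(u,x)$ to $v$. What remains is $\exp(\sum_{n>0}\mu(-n)x^n/n)$ times a polynomial in $x^{\pm1}$, the $x_{t,n}$, and the series $\sum_{n>0}h_t(-n)x^{n-1}$ and their derivatives. The map $\phi_\xi$ sends the exponential to $e^{\la\mu,\xi\ra x}$ and these series to constants. The map $\chi_\eta$ sends them to $(1+x)^{\la\mu,\eta\ra}$ and $\la h_t,\eta\ra/(1+x)$. Finally, $x^{2N}Y(u,x)v\in\vac+xM(1)[[x]]$.
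\end{proof}

From here to the end of Section \ref{secclass} we take $q=1$. Let $\Lambda$ be the set of dominant elements of $Q$. Let $W$ be the universal principal $\mathcal W$-algebra of $\g$ at level $-h^\vee+\frac1{dp}$, and let $H$ be the Drinfeld--Sokolov reduction functor. We use three known facts.

\begin{itemize}
\item[(W1)] The Miura map embeds $W$ in $\bigcap_i\Ker_{M(1)}S_i$. The algebra $W$ is freely generated by vectors $T^j$ of weight $\deg P_j$ with symbols $P_j(x_{1,1},\dots,x_{\ell,1})$, where $P_1,\dots,P_\ell$ are homogeneous generators of $\C[\h]^\Weyl$. The map $w\mapsto(\eta\mapsto\chi_\eta(w))$ identifies Zhu's algebra $A(W)$ with the polynomials invariant under the shifted action of $\Weyl$. See \cite[Chapter 15]{FB}, \cite{Ar1}.
\item[(W2)] For $\mu\in Q$, the functor $H$ takes the Wakimoto module $\mathbb W_\mu$ to $F_{-\sqrt p\mu}$, and its highest weight vector represents $e^{-\sqrt p\mu}$. It takes the affine screening operator $\mathbb S_i:\mathbb W_\mu\to\mathbb W_{\mu-\alpha_i}$, which is a $\widehat\g$-homomorphism, to a nonzero multiple of $S_i$. See \cite[Chapter 7]{Fr}, \cite[Section 3]{ArF}.
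\item[(W3)] The reduction $M=H(\mathbb V_\lambda)$ of a Weyl module is $C_1$-cofinite. That is, the span $C_1(M)$ of all $w_{-1}u$, with $u\in M$ and $w\in W$ of positive weight, has finite codimension. See \cite[Proposition 4.1]{CDN}, and also \cite{Ar2}.
\end{itemize}

For simply-laced $\g$ the next statement is \cite[Conjecture 3.1]{AM4}, up to Feigin--Frenkel duality. It was proved in \cite{S1} for large $p$. A similar reduction to codimension one is used in \cite{BFN}.

\begin{proposition}\label{kernel}
We have $W=\bigcap_i\Ker_{M(1)}S_i$.
\end{proposition}

\begin{proof}
View $x_{t,n}$ as the coefficient of $z^{n-1}$ in the $t$-th coordinate of an arc $\xi(z)\in\h[[z]]$. For a reflection subgroup $\Gamma\subset\Weyl$, let $A_\Gamma$ be the ring of functions on arcs in $\h/\Gamma$. It is freely generated by the Taylor coefficients of the basic $\Gamma$-invariants of $\xi(z)$. By (W1), the symbols of $W$ span $A_\Weyl$. By Lemma \ref{lef}(iii), $\Ker_{M(1)}S_i=U(Vir_i)\vac\otimes F^\perp$, and its symbols span $A_{\la\sigma_i\ra}$. So it suffices to show that $\bigcap_iA_{\la\sigma_i\ra}=A_\Weyl$.

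An element $f$ of the intersection is $\Weyl$-invariant, so it lies in $A_{\la\sigma\ra}$ for every reflection $\sigma$. We may work with jets of a large finite order. Off the discriminant, $\h\to\h/\Weyl$ is an \'etale Galois covering, and so is the induced map of jets. Hence $f$ descends to a rational function on the jets of $\h/\Weyl$, regular at the jets based off the discriminant. The map $\h/\la\sigma\ra\to\h/\Weyl$ is \'etale at the points with stabilizer $\la\sigma\ra$. So the descended function is also regular at the jets based at the images of such points. The remaining jets form a subset of codimension at least two in an affine space. Therefore $f\in A_\Weyl$.
\end{proof}

\begin{lemma}\label{detect}
Every nonzero $W$-submodule of $F_\nu$ contains a homogeneous vector $u$ such that the polynomial $\eta\mapsto\chi_\eta(u)$ is nonzero.
\end{lemma}

\begin{proof}
Choose a homogeneous $u\ne0$ in the submodule for which level minus degree is minimal, and let $f$ be its symbol. If $f$ involves only the $x_{t,1}$, then it gives the top degree part of $\chi_\eta(u)$, and we are done. Otherwise let $n\ge2$ be maximal such that some $x_{t,n}$ occurs in $f$.

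The mode $T^j_n$ raises the level by $\deg P_j-n-1$. So its terms without annihilation operators raise the degree by at most $\deg P_j-3$. Its other terms raise the degree by at most $\deg P_j-2$. By the maximality of $n$, the part of $T^j_nu$ of degree $\deg u+\deg P_j-2$ is
$$n\sum_t(\partial_tP_j)(x_{1,1},\dots,x_{\ell,1})\,\frac{\partial f}{\partial x_{t,n}} .$$
The Jacobian of $P_1,\dots,P_\ell$ is nonzero, so this is nonzero for some $j$. Passing from $u$ to $T^j_nu$ then decreases level minus degree by $n-1$, a contradiction.
\end{proof}

\section{The vertex operator algebra $\WW_{1,p}(\g)$}

Let $V=\WW_{1,p}(\g)$, and put $V^\lambda=V\cap F_{-\sqrt p\lambda}$ for $\lambda\in Q$. The vector $-\sqrt p\lambda$ has $i$-type $(\la\lambda,\alpha_i^\vee\ra+1,1)$. The following result is due to \cite{FT}, \cite{S1}, \cite{LS}. We include a version of their argument.

\begin{proposition}\label{action}
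The group $G$ acts on $V$ by automorphisms fixing $\omega$. Its weight spaces are the $V^\lambda$, and the Chevalley generator $\mathsf f_i$ acts as the zero mode of $e^{a_i}\in V_L$.
\end{proposition}

\begin{proof}
Define $\mathsf f_i$ as stated, and let $\mathsf h_i$ act on $V^\lambda$ by $\la\lambda,\alpha_i^\vee\ra$. Both are derivations of $V$ which kill $\omega$.

If $n=\la\lambda,\alpha_i^\vee\ra\ge0$, then $\mathsf f_i^n:V^\lambda\to V^{\sigma_i\lambda}$ is injective by Lemma \ref{lef}(i). It is also surjective. Indeed, by Lemma \ref{lef}(ii), any $v\in V^{\sigma_i\lambda}$ equals $\mathsf f_i^nu$ with $\tS_iu=0$. For $l\ne i$, the operator $\mathsf f_i^n$ kills $\tS_lu\in F_{n+1,s}\otimes F^\perp$, where $s=1+\la a_i,b_l\ra\le1+p_i/p\le p_i$. So $\tS_lu=0$.

The conformal weight spaces are finite-dimensional, so $\mathsf h_i,\mathsf f_i$ extend uniquely to an $\mathfrak{sl}_2$-triple, with $\mathsf e_iV^\lambda\subset V^{\lambda+\alpha_i}$. A tensor killed by $\mathsf h_i$ and $\mathsf f_i$ is killed by $\mathsf e_i$. Hence $\mathsf e_i$ is a derivation and $\mathsf e_i\omega=0$.

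Let $l\ne i$ and $k=1-\la\alpha_l,\alpha_i^\vee\ra$. Since $\Delta_{a_l+ka_i}=1+k>1$, we have $\mathsf f_i^ke^{a_l}=0$, and so $(\operatorname{ad}\mathsf f_i)^k\mathsf f_l=0$. As $[\mathsf h_i,\mathsf f_l]=(k-1)\mathsf f_l$, the representation theory of $\mathfrak{sl}_2$ gives $[\mathsf e_i,\mathsf f_l]=0$. From $[\mathsf f_i,\mathsf e_l]=0$ it then gives $(\operatorname{ad}\mathsf e_i)^k\mathsf e_l=0$. Thus Serre's relations hold.
\end{proof}

Write $V=\bigoplus_{\lambda\in\Lambda}E_\lambda\otimes M_\lambda$, where $E_\lambda$ is the irreducible $G$-module of highest weight $\lambda$ and $M_\lambda\subset V^\lambda$ is the space of highest weight vectors. By Lemma \ref{lef}(iii),
\begin{equation}\label{mult}
M_\lambda=\bigcap_i\Ker_{F_{-\sqrt p\lambda}}S_i^{\la\lambda,\alpha_i^\vee\ra+1}\ \ni\ v_\lambda:=e^{-\sqrt p\lambda}.
\end{equation}
In particular, $V^G=W$ by Proposition \ref{kernel}. Since $\la\eta_0,a_i\ra=p_i-1$, the vector $\eta_0$ is dominant and lies in $L^\circ$. Hence
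\begin{equation}\label{growth}
\wt v_\lambda\ge\tfrac p2\la\lambda,\lambda\ra ,
\end{equation}
and $V=\bigoplus_{N\ge0}V_N$ with $V_0=\C\vac$.

Call $\eta\in L^\circ$ \emph{negative} if $\eta_0-\eta$ is dominant. Every shifted $\Weyl$-orbit in $L^\circ$ has exactly one negative element, and $0$ is negative. Let $\sigma_0$ be the longest element of $\Weyl$, and put $\lambda^*=-\sigma_0\lambda$. For $\lambda\in\Lambda$, let $u_\lambda\in F_{\sqrt p\lambda}$ be a lowest weight vector of the $G$-module generated by $v_{\lambda^*}$.

\begin{theorem}\label{CT}
If $\lambda\in\Lambda$ and $\eta$ is negative, then $\chi_{\eta-\sqrt p\lambda}(u_\lambda)\ne0$.
\end{theorem}

We postpone the proof to the appendix and draw the consequences.

\begin{theorem}\label{soc}
For $\nu\in L^\circ$, the $V$-module $V_{L+\nu}$ has a unique irreducible submodule $X(\nu)$. It contains $e^\eta$ for every negative $\eta\in L+\nu$. If $X(\nu')\cong X(\nu)$, then $\nu'\in L+\nu$. In particular, $V=X(0)$ is simple.
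\end{theorem}

\begin{proof}
Let $\eta\in L+\nu$ be negative and let $\lambda\in\Lambda$. Up to nonzero scalars, $e^{\eta-\sqrt p\lambda}$ is a coefficient of $Y(v_\lambda,x)e^\eta$, and $e^\eta$ is a coefficient of $Y(u_\lambda,x)e^{\eta-\sqrt p\lambda}$ by Theorem \ref{CT}. Since $Q=\Lambda-\Lambda$, all such vectors $e^\eta$ generate the same submodule. Call it $X(\nu)$.

Let $M\ne0$ be a cyclic $W$-submodule of $V_{L+\nu}$. It projects nontrivially to only finitely many Fock modules $F_{\nu_1},\dots,F_{\nu_r}$. After renumbering, there is an open cone of dominant $\lambda$ on which $\la\lambda,\nu_1\ra>\la\lambda,\nu_t\ra$ for all $t>1$. For $\lambda\in\Lambda$ in a suitable translate of this cone, $\nu_1-\sqrt p\lambda$ is negative and
$$\Delta_{\nu_1-\sqrt p\lambda}<\Delta_{\nu_t-\sqrt p\lambda}\qquad(t>1).$$
These $\lambda$ are Zariski dense. So by Lemma \ref{detect} we can choose one of them, and a homogeneous $y\in M$, such that the component $y_1\in F_{\nu_1}$ of $y$ satisfies $\chi_{-\sqrt p\lambda}(y_1)\ne0$. By skew-symmetry, $Y(v_\lambda,x)y_1$ has a nonzero component of level zero. Consequently,
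\begin{equation}\label{low}
\text{the lowest weight space of }\ \sum_n(v_\lambda)_nM\ \text{ is }\ \C e^{\nu_1-\sqrt p\lambda}.
\end{equation}
Thus every nonzero $V$-submodule of $V_{L+\nu}$ contains $X(\nu)$.

Now let $\Phi:X(\nu')\to X(\nu)$ be an isomorphism, and let $\eta'\in L+\nu'$ be negative. Apply \eqref{low} to the $W$-module generated by $\Phi(e^{\eta'})$. It shows that $\Phi(e^{\eta'-\sqrt p\lambda})$ is proportional to $e^{\nu_1-\sqrt p\lambda}$. By (W1), the two exponents lie in the same shifted orbit. Both are negative, so $\eta'=\nu_1\in L+\nu$.
\end{proof}

\begin{corollary}\label{c1}
Each $M_\lambda$ is an irreducible $C_1$-cofinite $W$-module.
\end{corollary}

\begin{proof}
If a compact Lie group acts continuously on a simple vertex operator algebra, then the multiplicity spaces are irreducible modules for the fixed point algebra \cite{DLM}. We apply this to a maximal compact subgroup of $G$.

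Consider the map $\mathbb V_\lambda\to\mathbb W_\lambda$ which matches highest weight vectors, and let $n=\la\lambda,\alpha_i^\vee\ra$. The modules $\mathbb V_\lambda$ and $\mathbb W_{\lambda-(n+1)\alpha_i}$ have the same lowest conformal weight, and the top component of the latter has no vector of $\h$-weight $\lambda$. So $\mathbb S_i^{n+1}$ kills the image of $\mathbb V_\lambda$. By (W2) and \eqref{mult} we obtain a nonzero map $H(\mathbb V_\lambda)\to M_\lambda$. It is surjective by irreducibility, and (W3) applies.
\end{proof}

\section{The $C_2$-cofiniteness of $\WW_{1,p}(\g)$}

Let $\theta$ be the highest root and $N_0=\wt v_\theta$. The $G$-module generated by $v_\theta$ is a copy of $\g$ which contains $u_\theta$. The formula $u_{2N_0-1}v=B(u,v)\vac$ defines an invariant bilinear form on it. By Theorem \ref{CT} with $\eta=0$ we have $B(u_\theta,v_\theta)\ne0$, so $B$ is nondegenerate. Choose dual bases $u^t\in F_{\mu_t}$ and $\tilde u^t\in F_{-\mu_t}$. The nonzero $\mu_t$ are the vectors $\sqrt p\,\alpha$, where $\alpha$ runs over the roots. By $G$-invariance,
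$$C(x)=\sum_tY(u^t,x)\tilde u^t\in W((x)).$$

\begin{lemma}\label{key}
Let $\xi,\eta\in\h$.
\begin{itemize}
\item[(i)] If $\phi_\xi(C(x))$ is a rational function, then $\xi=0$.
\item[(ii)] If $\chi_\eta(C(x))$ is a rational function, then $\eta\in L^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{wick}, $x^{2N_0}\phi_\xi(C(x))=\sum_{z\in\C}e^{zx}f_z(x)$, where $f_z$ is a polynomial and $f_z(0)$ is the number of $t$ with $\la\mu_t,\xi\ra=z$. The functions $e^{zx}$ are linearly independent over $\C(x)$. Hence $f_z=0$ for $z\ne0$, and $\xi$ is orthogonal to every root.

For (ii), group the terms by the class of $\la\mu_t,\eta\ra$ modulo $\Z$. The functions $(1+x)^z$, for $z$ in distinct classes, are linearly independent over $\C(x)$, because their monodromies at $x=-1$ differ. The same argument gives $\la\mu_t,\eta\ra\in\Z$ for all $t$.
\end{proof}

\begin{proposition}\label{nil}
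The images $\overline T{}^j$ of the $T^j$ in $\PP(V)$ are nilpotent.
\end{proposition}

\begin{proof}
Let $R$ be the quotient of $\PP(V)$ by its nilradical. Let $u\in V^\lambda$ be homogeneous, with $\lambda\ne0$. The vector $(u_{-1})^n\vac\in F_{-n\sqrt p\lambda}$ has weight linear in $n$, whereas $\Delta_{-n\sqrt p\lambda}$ grows quadratically. So it vanishes for large $n$, and $u$ maps to zero in $R$. The kernel of $V\to R$ is $G$-stable, so it contains every nontrivial irreducible $G$-submodule. Hence $W\to R$ is surjective, and $R$ is generated by the $\overline T{}^j$.

Let $\psi$ be a character of $R$, and choose $\xi$ with $P_j(\xi)=\psi(\overline T{}^j)$ for all $j$. Then $\psi=\phi_\xi$ on $W$. The coefficients of the positive powers of $x$ in $C(x)$ lie in $C_2(V)$, so $\phi_\xi(C(x))$ is a polynomial in $x^{-1}$. Lemma \ref{key}(i) gives $\xi=0$. Thus $\psi(\overline T{}^j)=0$ for every $\psi$, and the Nullstellensatz gives $\overline T{}^j=0$ in $R$.
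\end{proof}

The reordering in the next proof follows an idea of Nahm \cite{Nah}.

\begin{proposition}\label{finite}
The ideal generated by $\overline T{}^1,\dots,\overline T{}^\ell$ has finite codimension in $\PP(V)$.
\end{proposition}

\begin{proof}
Let $D\subset V$ be the preimage of this ideal. It contains $w_{-j}v$ whenever $j\ge1$ and $w\in W$ has positive weight. Fix a finite generating set of the monoid $\Lambda$, including $0$, and let $U\subset V$ be the sum of the corresponding isotypic components. By Corollary \ref{c1}, there is an $s$ such that all vectors of weight greater than $s$ in the $W$-module $U$ lie in $C_1(U)$. Let $U^{(n)}$ be the span of the monomials
$$y^1_{m_1}\cdots y^n_{m_n}\vac\qquad(y^t\in U\text{ homogeneous},\ m_t\in\Z).$$

We claim that such a monomial lies in $D$ if its weight $N$ exceeds $ns$. We use induction on $\Sigma=\sum_t\wt y^t$. Li's decreasing filtration \cite{Li} satisfies $\mathcal F^0=V$, $\mathcal F^1=C_2(V)$ and $y_m\mathcal F^k\subset\mathcal F^{k-m-1}$. The monomial therefore lies in $\mathcal F^{N-\Sigma}$, which settles the case $\Sigma\le ns$.

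If $\Sigma>ns$, then some $y^t$ has weight greater than $s$. By linearity we may assume that $y^t=w_{-1}y$, with $y\in U$ and $w\in W$ of positive weight. Then
$$y^t_m=\sum_{j\ge0}\bigl(w_{-1-j}\,y_{m+j}+y_{m-1-j}\,w_j\bigr).$$
Move $w_j$ to the right, where it kills $\vac$. Move $w_{-1-j}$ to the left, where it produces an element of $D$. In each commutator term, $y^t$ is replaced by $y$, and another factor $y^{t'}$ is replaced by $w_ky^{t'}\in U$ with $k\ge0$. This lowers $\Sigma$ and preserves $n$ and $N$. The claim follows.

An element $\lambda\in\Lambda$ is a sum of $n\le\la\lambda,\rho^\vee\ra$ nonzero generators, and then $v_\lambda\in U^{(n)}$. Since $M_\lambda$ is irreducible, it is spanned by the vectors $w_mv_\lambda$ with $w\in W$. As $U^{(n+1)}$ is $G$-stable, it contains $E_\lambda\otimes M_\lambda$. By \eqref{growth}, only components with $\la\lambda,\lambda\ra\le N$ meet $V_N$. Hence $V_N\subset U^{(n)}$ for some $n\le1+|\rho^\vee|\sqrt N$. For large $N$ we have $N>ns$, and so $V_N\subset D$.
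\end{proof}

\begin{theorem}\label{c2}
The vertex operator algebra $\WW_{1,p}(\g)$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
By Propositions \ref{nil} and \ref{finite}, the commutative algebra $\PP(V)$ has a finitely generated nilpotent ideal of finite codimension. So it is finite-dimensional.
\end{proof}

\section{Classification of irreducible $\WW_{1,p}(\g)$-modules}\label{secclass}

By Theorem \ref{c2} and \cite{Z}, the algebra $V$ has finitely many irreducible modules, and their weight spaces are finite-dimensional. The group $G$ permutes their isomorphism classes by twisting. It has no nontrivial finite quotient, so it fixes each class.

\begin{proof}[Proof of Theorem \ref{class}]
By Theorem \ref{soc}, $V$ is simple and the modules $X(\nu)$, $\nu\in L^\circ/L$, are inequivalent. The only irreducible submodule of $V_L$ is $V\ne V_L$, so $V$ is irrational. It remains to show that every irreducible module $X$ is one of the $X(\nu)$.

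The top component of $X$ contains an eigenvector $y$ for $A(W)$. By (W1), there is an $\eta\in\h$ with $o(w)y=\chi_\eta(w)y$ for all $w\in W$. For $k\ge2$ the vector $\Res_x x^{-k}(1+x)^{N_0}C(x)$ lies in Zhu's subspace $O(V)$, so it acts by zero on $y$. Hence $(1+x)^{N_0}\chi_\eta(C(x))$ is a polynomial in $x^{-1}$, and Lemma \ref{key}(ii) gives $\eta\in L^\circ$. After a shifted Weyl transformation we may assume that $\eta$ is negative. Then $e^\eta\in X':=X(\eta)$. Both $y$ and $e^\eta$ have weight $\Delta=\Delta_\eta$.

Suppose that $X\not\cong X'$. Bases of the weight spaces $X_\Delta$ and $X'_\Delta$, taken together, define a vector $m$ in a direct sum of copies of $X$ and $X'$. By Schur's lemma $m$ generates this sum, so the sum is spanned by the vectors $v_nm$, $v\in V$ (cf.\ \cite{LL}). Therefore the affine subspace
$$\{v\in V:\ o(v)|_{X_\Delta}=1,\ \ o(v)|_{X'_\Delta}=0\}$$
is nonempty. It is $G$-stable, because $G$ fixes the isomorphism classes of $X$ and $X'$. Averaging over a maximal compact subgroup, we find in it an element $w\in V^G=W$. Applying $o(w)$ to $y$ gives $\chi_\eta(w)=1$, and applying it to $e^\eta$ gives $\chi_\eta(w)=0$. This contradiction shows that $X\cong X(\eta)$.
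\end{proof}

\section{The vertex algebras $\WW_{q,p}(\g)$, $q\ge2$}

Now let $q\ge2$ and $V=\WW_{q,p}(\g)$. Let $\alpha_1$ be a long simple root. Unless stated otherwise, the rank one notation of Section \ref{screen} refers to $i=1$.

Let $K_n$ be the joint kernel of $S_1$ and $\tS_1$ on $F_{1-nq,1}$. The quotient map $\WW_{q,p_1}\to L^{Vir}(c,0)$ of \cite{FGST}, \cite{TW} restricts to a homomorphism of vertex operator algebras
$$\pr:K_0\to L^{Vir}(c,0).$$
The functional $\phi_0$, which takes the coefficient of the vacuum, factors through $\pr$. Let $J$ be the largest Virasoro submodule of $F_{1,1}$ with no component of weight zero. Then $J\cap K_0=\Ker\pr$.

\begin{lemma}\label{frac}
The coefficients of $Y(e^{\beta_{2,1}},x)$ map $\Ker_{F_{0,1}}\tS_1$ into $J$.
\end{lemma}

\begin{proof}
The images span a Virasoro submodule of $\Ker_{F_{1,1}}\tS_1$, since $e^{\beta_{2,1}}$ is primary and $\la\beta_{2,1},b_1\ra=1$. We must show that $\phi_0$ vanishes on it. For homogeneous $y\in\Ker_{F_{0,1}}\tS_1$ write
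$$\phi_0(Y(e^{\beta_{2,1}},x)y)=f(y)\,x^{-h_{2,1}-\wt y}.$$
The space $\Ker_{F_{1,1}}\tS_1$ has no nonzero vector of weight one, so $\phi_0\circ L(1)$ vanishes on it. Commuting $L(1)$ with the primary field gives
$$(h_{2,1}-\wt y)f(y)+f(L(1)y)=0 .$$
Since $h_{2,1}-h_{0,1}=p_1/q-1\notin\Z$, the first factor is never zero. By induction on the level, $f=0$.
\end{proof}

Consider a path in the Dynkin diagram which starts at $\alpha_1$, and number its nodes $1,\dots,m$. Root lengths do not increase along the path, so $\la a_{t+1},b_t\ra=1$ for $t<m$. The next lemma uses the modules $F_{kq,s}$ and the operators $S^{[jq]}$. They play the role of the twisted modules and of the operator $G^{tw}$ in \cite{AM2}.

\begin{lemma}\label{path}
Let $m\ge2$, and suppose that
$$\la\nu,b_1\ra=0,\qquad \la\nu,b_t\ra=q-1\quad(1<t<m),\qquad \la\nu,b_m\ra=kq-1$$
for an integer $k\le0$. If $u\in F_\nu$ is killed by $\tS_1,\dots,\tS_m$, then $u\in J\otimes F^\perp$.
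\end{lemma}

\begin{proof}
In this paragraph the rank one notation refers to $i=m$. The vector $\nu$ has $m$-type $(kq,1)$. By Proposition \ref{ff} and \eqref{socle},
$$u=\sum_{j\ge1-k}S_m^{[jq]}u_j,\qquad u_j\in\LL_{k+2j,1}\otimes F^\perp\subset F_{\nu-jqa_m}.$$
Only $j\ge1$ occurs. For $t<m$, Lemma \ref{torus} gives $\sum_j\pm S_m^{[jq]}\tS_tu_j=0$. Here $\tS_tu_j\in\LL_{k+2j,s}\otimes F^\perp$, with $s=1$ if $t<m-1$, and with $s=2$ if $t=m-1$ by Lemma \ref{fusion}. The map \eqref{socle} is injective, so $\tS_tu_j=0$ for all $j$ and all $t<m$.

We return to $i=1$ and use induction on $m$. Let $m=2$. By its definition, $S_2^{[jq]}u_j$ is a finite linear combination of coefficients of a normally ordered product of $jq$ fields $Y(e^{a_2},z_t)$, applied to $u_j$. This product equals $Y(e^{a_2},z_1)\cdots Y(e^{a_2},z_{jq})$ times a monomial and the series $\prod_{t<t'}(1-z_{t'}/z_t)^{-2p_2/q}$. Each field preserves $\Ker\tS_1$. So $u$ is a linear combination of coefficients of series $Y(e^{a_2},x)y$, with $y\in F_{\nu-a_2}$ and $\tS_1y=0$. The vectors $a_2$ and $\nu-a_2$ have $1$-types $(2,1)$ and $(0,1)$, and Lemma \ref{frac} gives the result.

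Let $m>2$. Then $\la\nu-jqa_m,b_{m-1}\ra=(1-j)q-1$, and the pairings with $b_t$ for $t<m-1$ are unchanged. By induction, $u_j\in J\otimes F^\perp$. Since $\alpha_m\perp\alpha_1$, the operator $S_m^{[jq]}$ acts only on the second factor.
\end{proof}

\begin{proposition}\label{vanish}
Let $\xi\perp\alpha_1$ and $0\ne\mu\in L$. Then $\phi_\xi(Y(u,x)v)=0$ for all $u\in V\cap F_\mu$ and $v\in V\cap F_{-\mu}$.
\end{proposition}

\begin{proof}
On $M(1)=F_{1,1}\otimes F^\perp$ we have $\phi_\xi=\phi_0\otimes\phi_\xi$. So $\phi_\xi$ vanishes on $\Ker\pr\otimes F^\perp$.

Suppose first that $\la\mu,\alpha_1\ra\ne0$. Then $u\in K_n\otimes F^\perp$ and $v\in K_{-n}\otimes F^\perp$ for some $n\ne0$. The screening operators satisfy the Leibniz rule up to sign, so products of $K_n$ and $K_{-n}$ lie in $K_0$. It suffices to show that the Virasoro intertwining operator $\pr\circ Y$, of type $\binom{L^{Vir}(c,0)}{K_n\ \ K_{-n}}$, is zero. If it is not, the symmetries of \cite{FHL} give a nonzero intertwining operator $\mathcal Y$ of type $\binom{K_{-n}'}{L^{Vir}(c,0)\ \ K_n}$, where $K_{-n}'$ is the contragredient module. Then $\mathcal Y(\vac,x)$ is a nonzero homomorphism whose image is an $L^{Vir}(c,0)$-module. By \cite{Wa}, the lowest weight of this image is some $h_{r,s}$ with $0<r<q$ and $0<s<p_1$. But
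$$|p_1r-qs|\le p_1q-p_1-q<|p_1(1+nq)-q| ,$$
so $h_{r,s}$ is smaller than every weight of $K_{-n}$. This is a contradiction.

Now let $\mu\perp\alpha_1$. Choose a shortest path $1,\dots,m$ with $\la\mu,\alpha_m\ra\ne0$. Since $\phi_\xi\circ L(-1)=0$ on $M(1)$, skew-symmetry allows us to exchange $u$ and $v$. So we may assume that $\la\mu,b_m\ra=-nq$ with $n\ge1$. Choose $\eta\perp\alpha_1$ with $\la\eta,b_t\ra=q-1$ for $2\le t\le m$. The coefficients of $Y(e^\eta,x)u$ are killed by $\tS_1,\dots,\tS_m$. By Lemma \ref{path}, with $k=1-n$, they lie in $J\otimes F^\perp$. The operator $Y(e^\eta,x)$ acts only on the second factor, and it is injective. Hence $u\in(J\cap K_0)\otimes F^\perp=\Ker\pr\otimes F^\perp$. Since $\Ker\pr$ is an ideal of $K_0$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{neg} and \ref{main}]
Let $\xi\perp\alpha_1$. Define $\psi:V\to\C$ to be $\phi_\xi$ on $V\cap M(1)$, and zero on $V\cap F_\mu$ for $\mu\ne0$. By Proposition \ref{vanish}, we have $\psi(u_{-2}v)=0$ and $\psi(u_{-1}v)=\psi(u)\psi(v)$ for all $u,v\in V$. Also $\psi(\omega)=\frac12\la\xi,\xi\ra$. This proves Theorem \ref{neg}.

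If $\ell\ge2$, we obtain infinitely many characters of $\PP(V)$, so $V$ is not $C_2$-cofinite. The case $q=1$ of Theorem \ref{main} is Theorem \ref{c2}. The case $\ell=1$, $q\ge2$ is proved in \cite{AM2}, \cite{TW}.
\end{proof}

\section{Appendix: A product of constant terms}

Here $q=1$, and we prove Theorem \ref{CT}. We factor the matrix coefficient along a reduced word, as in the Gindikin--Karpelevich formula. The rank one factors are constant terms of the kind used in \cite{AM1}. They are evaluated by the Morris identity \cite{Mo}. For $A,B,k\in\Z_{\ge0}$ it says that the constant term of
$$\prod_{r=1}^n(1+x_r)^A(1+x_r^{-1})^B\prod_{r\ne r'}\Bigl(1-\frac{x_r}{x_{r'}}\Bigr)^k$$
is equal to
$$\prod_{j=0}^{n-1}\frac{(A+B+jk)!\,((j+1)k)!}{(A+jk)!\,(B+jk)!\,k!}.$$

\begin{lemma}\label{refl}
Fix $i$ and $n\ge0$. There is a constant $c_n\ne0$ such that
$$\chi_\eta(S_i^nu)=c_n\prod_{j=0}^{n-1}\binom{\la a_i,\eta\ra+jp_i}{p_i-1}\;\chi_{\sigma_i\cdot\eta}(u)$$
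for all $u\in\LL_{n+1,1}\otimes F^\perp$ and $\eta\in\h$.
\end{lemma}

\begin{proof}
The vectors $\eta$ and $\sigma_i\cdot\eta$ have the same projection to $\alpha_i^\perp$, so we may work in rank one. For homogeneous $v\in F_\mu$ and $k\ge1$, the iterate formula for $Y(L(-k)v,x)$ gives
$$\chi_\eta(L(-k)v)=(-1)^k(k\Delta_\eta+\wt v-\Delta_{\eta+\mu})\,\chi_\eta(v).$$
Now $u\in F_{-na_i/2}$ and $S_i^nu\in F_{na_i/2}$. Moreover,
$$\Delta_{\sigma_i\cdot\eta}=\Delta_\eta,\qquad \Delta_{\sigma_i\cdot\eta-na_i/2}=\Delta_{\eta+na_i/2}.$$
So both sides of the asserted identity satisfy the same recursion, and it suffices to take $u=e^{-na_i/2}$. With $t=\la a_i,\eta\ra$, the left side is then
$$\Res_{x_1,\dots,x_n}\prod_{r<r'}(x_r-x_{r'})^{2p_i}\prod_rx_r^{-np_i}(1+x_r)^t .$$
For integers $t\ge p_i-1$ this is, up to a fixed sign, the Morris constant term with $A=t-p_i+1$, $B=p_i-1$ and $k=p_i$. That gives the formula for such $t$. Both sides are polynomials in $t$, so it holds in general.
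\end{proof}

\begin{proof}[Proof of Theorem \ref{CT}]
Choose a reduced expression $\sigma_0=\sigma_{i_m}\cdots\sigma_{i_1}$, and put
$$\tau_k=\sigma_{i_k}\cdots\sigma_{i_1},\qquad \gamma_k=\tau_{k-1}^{-1}\alpha_{i_k},\qquad n_k=\la\lambda^*,\gamma_k^\vee\ra .$$
The $\gamma_k$ are positive roots, so $n_k\ge0$. The vectors $y_0=v_{\lambda^*}$ and $y_k=S_{i_k}^{n_k}y_{k-1}$ are extremal vectors of a copy of $E_{\lambda^*}$, and $y_m$ is a nonzero multiple of $u_\lambda$. We have $S_{i_k}^{n_k+1}y_{k-1}=0$. So by Lemma \ref{lef}(iii), Lemma \ref{refl} applies to $y_{k-1}$.

The vector $\zeta=(\eta_0-\eta)^*$ is dominant. Put $\nu_k=\eta_0+\tau_k(\zeta+\sqrt p\lambda^*)$. Then $\nu_m=\eta-\sqrt p\lambda$ and $\sigma_{i_k}\cdot\nu_k=\nu_{k-1}$. Hence $\chi_{\eta-\sqrt p\lambda}(u_\lambda)$ is a nonzero multiple of
$$\prod_{k=1}^m\ \prod_{j=0}^{n_k-1}\binom{\la a_{i_k},\nu_k\ra+jp_{i_k}}{p_{i_k}-1}.$$
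Since $\tau_k^{-1}\alpha_{i_k}=-\gamma_k$, we have
$$\la a_{i_k},\nu_k\ra+jp_{i_k}=-1-\sqrt p\,\la\gamma_k,\zeta\ra-(n_k-1-j)p_{i_k}<0 .$$
Therefore none of the factors vanishes.
\end{proof}

\end{document}
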